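# Pathwise Uniqueness for Stochastic Heat Equations with Nondegenerate Sobolev Coefficients: the Critical Index 5/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove pathwise uniqueness for the stochastic heat equation with multiplicative white noise when the noise coefficient stays away from zero and has $s>5/6$ derivatives in $L^2$. For every $s<5/6$ we construct a vector-valued coefficient for which it fails. If smoothness is measured in $L^q$, $2\le q\le4$, the critical index is $\frac23+\frac1{3q}$. The uniqueness theorem covers coefficients whose Hölder exponent is arbitrarily close to $1/3$.

*AMS subject classifications.* Primary 60H15. Secondary 60G60, 60H40.

## 1. Introduction

Let $W=(W^1,\dots,W^m)$ consist of independent space-time white noises on $\mathbb R_+\times\mathbb R$. Let $\sigma:\mathbb R\to\mathbb R^m$ be continuous and let $b$ be Lipschitz. We study
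$$\partial_tX=\tfrac12\Delta X+b(X)+\sigma(X)\cdot\dot W.\tag{1.1}$$
Mytnik and Perkins [MP] proved pathwise uniqueness when $m=1$ and $\sigma$ is Hölder continuous of order $\gamma>3/4$. Li, Xiong and Yang [LXY] recently reached $\gamma=3/4$. Mueller, Mytnik and Perkins [MMP] showed that uniqueness fails for $\sigma(a)=|a|^\gamma$ with $\gamma<3/4$. Thus the analogue of the Yamada–Watanabe theorem [YW] is complete.

For ordinary stochastic equations there is a second classical theorem, which applies to coefficients that stay away from zero. Nakao [N] showed that bounded variation then suffices, and Le Gall [LG] weakened this to finite quadratic variation. In effect, smoothness of order $1/2$ is needed only in $L^2$, not uniformly. Barlow's examples [B] show that nondegeneracy alone is not enough.

What is the corresponding theorem for (1.1)? Nondegeneracy is now known to give uniqueness in law for every Hölder exponent, for the driftless equation on the circle (Han [H1, H2]). But we know of no pathwise uniqueness theorem for (1.1) with a coefficient that is not locally $3/4$-Hölder. Even $\sigma(a)=1+\sqrt{|a|}$ is not covered. In this paper we find the sharp order of smoothness in $L^2$.

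We assume that $\sigma=\sigma_0+\sigma_1$, with both terms continuous, and that for some $\gamma_0>3/4$, $q\in[1,4]$, $s\in(0,1]$ and $c_0,C_0>0$,
$$|\sigma_0(a+\xi)-\sigma_0(a)|\le C_0|\xi|^{\gamma_0}\quad\text{for }|\xi|\le1,\tag{1.2}$$
$$\|\sigma_1(\cdot+\xi)-\sigma_1\|_{L^q(\mathbb R)}\le C_0|\xi|^s\quad\text{for }|\xi|\le1,\tag{1.3}$$
$$|\sigma(a)|\ge c_0\quad\text{whenever }\operatorname{dist}(a,\operatorname{supp}\sigma_1)\le c_0.\tag{1.4}$$
So $\sigma$ may vanish, but not where it is rough. Put
$$s_*(q)=\tfrac13+\tfrac1q\quad(1\le q\le2),\qquad s_*(q)=\tfrac23+\tfrac1{3q}\quad(2\le q\le4).$$

Let $p_t$ be the heat kernel and $P_t$ its semigroup. Let $C_{tem}$ be the space of continuous $f$ with $\sup_x|f(x)|e^{-\lambda|x|}<\infty$ for all $\lambda>0$. A solution of (1.1) is an adapted process with paths in $C(\mathbb R_+,C_{tem})$ such that
$$X_t(x)=P_tX_0(x)+\int_0^t\!\!\int p_{t-r}(x-y)\big[b(X_r(y))\,dy\,dr+\sigma(X_r(y))\cdot W(dr,dy)\big].$$
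Throughout, $X_0$ is deterministic, bounded and continuous.

**Theorem 1.1.** *Assume (1.2)–(1.4) with $s>s_*(q)$. Then pathwise uniqueness holds for (1.1), and there is a solution adapted to the filtration of $W$.*

**Theorem 1.2.** *Let $2\le q\le4$ and $0<s<s_*(q)$. There are $m\in\mathbb N$ and a Hölder continuous $\sigma:\mathbb R\to\mathbb R^m$ with the following properties. It is constant outside a compact set, $|\sigma|\equiv1$, and (1.3) holds with $\sigma_1=\sigma$. Pathwise uniqueness fails for (1.1) with $b=0$ and $X_0=0$.*

Taking $q=2$ identifies $5/6$ as the critical index in the Sobolev scale $H^s$.

**Corollary 1.3.** *The conclusions of Theorem 1.1 hold in each of the following cases.*

*(a) $\inf|\sigma|>0$, and $\sigma$ is absolutely continuous with $\sigma'\in L^q(\mathbb R)$ for some $q>3/2$.*

*(b) $\sigma(a)=1+|a|^\gamma$ with $1/3<\gamma\le1$.*

*(c) $\sigma(a)=(|a|^\gamma,\varepsilon)$ with $1/3<\gamma\le1$ and $\varepsilon\ne0$.*

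**Proof.** In (a) take $\sigma_1=\sigma$ and $s=1$ if $q\le4$, and $\sigma_0=\sigma$ if $q>4$. In (b) and (c) obtain $\sigma_1$ by multiplying $|a|^\gamma$ by a smooth cutoff. Its derivative is in $L^q$ for some $q>3/2$, and $\sigma-\sigma_1$ is Lipschitz. ∎

By (c), an arbitrarily small independent additive noise restores pathwise uniqueness in the example of [MMP] when $\gamma>1/3$. Prokaj [P] found a similar effect for Tanaka's equation.

**Remark 1.4.** Theorem 1.1 holds for every $m\ge1$, while our counterexample uses several noises. We do not treat $s=s_*(q)$. We expect, but do not prove, that $s_*(q)$ is also critical for $3/2<q<2$, and that $1/3$ is critical in (b).

The following heuristic explains the exponent. The key idea of [MP] is that where two solutions are close, the noise driving their difference is small, and this makes them closer still. Start two solutions from the same profile, run them for a time $\tau$, and put $w=\tau^{1/4}$. A bound $d$ on their difference improves to $wd^\gamma$. The fixed point of this map is $o(\tau)$ exactly when $\gamma>3/4$.

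If the noise is nondegenerate, the solution spreads its values over an interval of length $w$ during this time. The modulus of $\sigma$ therefore enters only through its mean square over that interval. At worst, the whole norm in (1.3) is carried by one such interval. Then $d$ improves to $w^{1-1/q}d^s$, with fixed point $w^{(1-1/q)/(1-s)}$. The solution is in that interval with probability about $w$. The mean error is thus $o(w^4)$ when $(1-1/q)/(1-s)>3$, that is, when $s>\frac23+\frac1{3q}$.

Besides the iteration from [MP], we use the idea of [LXY] of summing short-time errors by a linear $L^1$ estimate. We also freeze the coefficient as in Fournier and Printems [FP]. The counterexample follows [MMP] in injecting many small clusters, one of which becomes large. To isolate that cluster we use the second moment method and sprinkling, as in percolation theory.

Section 2 reduces Theorem 1.1 to a short-time estimate, Proposition 2.3. Section 3 gives occupation bounds, and Section 4 uses them to prove that proposition. Theorem 1.2 is proved in Section 5.

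**Convention on constants.** Positive constants $c,C$ may change from line to line. We write $\|\cdot\|_j$ for the norm in $L^j(\Omega)$ and $E_r$ for conditional expectation given $\mathcal F_r$.

## 2. Proof of Theorem 1.1

Decreasing $s$ or $\gamma_0$ preserves (1.2) and (1.3), so we assume $s<1$ and $\gamma_0<7/8$. For $d=2^{-n}\le1$, a *$d$-cell* is an interval $[id,(i+1)d)$. Let $\omega_d$ be the step function whose value on this cell is the diameter of $\sigma_1([(i-1)d,(i+2)d])$. Thus
$$|\sigma_1(a+\xi)-\sigma_1(a)|\le\omega_d(a)\quad\text{for }|\xi|\le d.\tag{2.1}$$

**Lemma 2.1.** $\|\omega_d\|_{L^q}\le Cd^s$.

**Proof.** Let $g_k$ be a smooth mollification of $\sigma_1$ at scale $2^{-k}$. By (1.3),
$$\|g_k-\sigma_1\|_{L^q}\le C2^{-ks},\qquad\|g_k'\|_{L^q}\le C2^{k(1-s)}.$$
If $I$ is an interval of length $3d$, $f\in C^1$ and $0<l\le d$, then
$$\operatorname{diam}f(I)\le Cd^{1-1/q}\|f'\|_{L^q(I)},\qquad\sup_I|f|\le l^{-1/q}\|f\|_{L^q(I)}+l^{1-1/q}\|f'\|_{L^q(I)}.$$
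Write $\sigma_1=g_n+\sum_{k\ge n}(g_{k+1}-g_k)$. Apply the first inequality to $g_n$, and the second, with $l=2^{-k}$, to $g_{k+1}-g_k$. Since $s>1/q$, the sequence of values of $\omega_d$ has $\ell^q$ norm at most $Cd^{s-1/q}$. ∎

If $q<2$, then $\|\omega_d\|_{L^2}\le d^{1/2-1/q}\|\omega_d\|_{L^q}$, and $s+\frac12-\frac1q>\frac56$. Sections 3 and 4 use (1.3) only through Lemma 2.1. In those sections we may therefore assume
$$2\le q\le4,\qquad\tfrac23+\tfrac1{3q}<s<1.\tag{2.2}$$
The lemma also gives $\sup\omega_d\le Cd^{s-1/q}$. Hence, with $\gamma=\gamma_0\wedge(s-1/q)>0$,
$$|\sigma(a+\xi)-\sigma(a)|\le C(|\xi|^\gamma+|\xi|).\tag{2.3}$$

In particular $\sigma$ has linear growth. Fix $0<t_*<T$. The standard moment estimates (see [S] and [MP, Section 2]) show that every solution satisfies, for all $j\ge 2$ and $t\le T+1$,
$$\|X_t(x)\|_j\le C_j,\qquad\|X_t(x)-P_tX_0(x)\|_j\le C_jt^{1/4},\tag{2.4}$$
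$$\|X_t(x)-X_r(y)\|_j\le C_j(t_*)\big(|t-r|^{1/4}+|x-y|^{1/2}\big)\quad\text{for }r,t\in[t_*/2,T+1].\tag{2.5}$$
The bounds are uniform in space because $X_0$ is bounded.

Let $\|f\|_\rho=\int|f(x)|e^{-\sqrt{1+x^2}}dx$. We need the following known fact.

**Lemma 2.2.** *Let $\beta$ be a bounded predictable $\mathbb R^m$-valued field. Let $v$ be a mild solution on $[r,t]$ of $\partial_tv=\frac12\Delta v+G+v\beta\cdot\dot W$, where $v$ and $G$ are predictable with bounded second moments. If $v_r\ge0$ and $G\ge0$, then $v_t\ge0$. In general,*
$$E\|v_t\|_\rho\le e^{(t-r)/2}E\|v_r\|_\rho+\int_r^te^{(t-r')/2}E\|G_{r'}\|_\rho\,dr'.$$

For $m=1$ this is [LXY, Proposition 2.1]; the positivity goes back to [Mu, S]. The general case reduces to $m=1$, because $e\cdot W$ is a white noise for any predictable unit vector field $e$, and we may take $e$ parallel to $\beta$.

Let $Y,Y'$ solve (1.1) on $[r,T]$ with the same Lipschitz coefficient $\tilde\sigma$. Lemma 2.2 and Gronwall's lemma give
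$$E\|Y_t-Y'_t\|_\rho\le C\,E\|Y_r-Y'_r\|_\rho,\tag{2.6}$$
where $C$ does not depend on $\tilde\sigma$.

**Proposition 2.3.** *There are $c,C>0$ with the following property. Let $X$ solve (1.1), let $\tau\in(0,1)$, and let $\tilde\sigma$ be Lipschitz with $\sup|\tilde\sigma-\sigma|\le\tau^2$. For $t_0\in[t_*,T]$, let $Z$ solve (1.1) with coefficient $\tilde\sigma$, starting from $Z_{t_0}=X_{t_0}$. Then*
$$E|X_t(x)-Z_t(x)|\le C\tau^{1+c}\quad\text{for all }t\in[t_0,t_0+\tau],\ x\in\mathbb R.$$
*The constants depend only on $t_*$, $T$, $b$, $\sup|X_0|$, $|\sigma(0)|$ and the constants in (1.2)–(1.4).*

**Proof of Theorem 1.1.** Let $X,\tau,\tilde\sigma$ be as in the proposition. Let $Y$ be the solution with coefficient $\tilde\sigma$ started from $X_0$. Put $t_i=t_*+i\tau$, and let $Z^i$ be the solution with coefficient $\tilde\sigma$ started from $X_{t_i}$ at time $t_i$. If $t_N\le t<t_{N+1}$, then
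$$X_t-Y_t=(X_t-Z^N_t)+\sum_{i<N}(Z^{i+1}_t-Z^i_t)+(Z^0_t-Y_t).$$
Use (2.6) from time $t_{i+1}$ for the $i$th summand, and from time $t_*$ for the last term. Proposition 2.3 and (2.4) give
$$\sup_{t\le T}E\|X_t-Y_t\|_\rho\le Ct_*^{1/4}+C(t_*)\tau^c.\tag{2.7}$$
Here the times $t\le t_*$ are covered by (2.4) alone.

By (2.3), the mollifications $\sigma^n$ of $\sigma$ are Lipschitz and converge uniformly to $\sigma$. Let $Y^n$ be the corresponding solutions. Letting $n\to\infty$, then $\tau\to0$, then $t_*\to0$ in (2.7) shows that $Y^n\to X$. As $X$ was any solution driven by $W$, pathwise uniqueness follows.

For large $n$ the $\sigma^n$ satisfy (1.2)–(1.4) with common constants. So (2.7) applies with $Y^n$ in the role of $X$, and $(Y^n)$ is Cauchy for $\sup_{t\le T}E\|\cdot\|_\rho$. The sequence is also tight in $C(\mathbb R_+,C_{tem})$, as in [MP, Section 2]. It therefore converges in probability in that space. By (2.4) we may pass to the limit in the mild equation. The limit is a solution adapted to $W$. ∎

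## 3. Occupation Bounds

In Sections 3 and 4 we work in the setting of Proposition 2.3 and assume, as we may, that $\tau$ is small.

A family of events holds *with overwhelming probability* (w.o.p.) if, for every $A$, each complement has probability at most $C_A\tau^A$. The constants $C_A$ must be uniform in all space and time variables. Following [EKY], we write $\xi\prec\zeta$ if, for each $\eta>0$, we have $|\xi|\le\tau^{-\eta}\zeta$ w.o.p. We use three elementary facts.

- An intersection of polynomially many (in $1/\tau$) such events holds w.o.p.
- If $\zeta$ is deterministic and $\|\xi\|_j\le C_j\zeta$ for all $j$, then $\xi\prec\zeta$.
- Let $N$ be a continuous martingale with $N_{t_0}=0$, and let $\zeta>0$ be $\mathcal F_{t_0}$-measurable. If $\langle N\rangle_t\prec\zeta^2$, then $N_t\prec\zeta$, by the exponential martingale inequality.

Let $\mathcal S=\{a:\operatorname{dist}(a,\operatorname{supp}\sigma_1)\le c_0/2\}$.

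**Lemma 3.1.** *Fix $\varepsilon,\eta\in(0,1)$. Let $a\in\mathcal S$, $d\ge\tau^2$ and $t_*/2\le r<t\le T+1$, with $t-r\le\tau^\varepsilon$. Then*
$$P\big(|X_t(x)-a|\le d\,\big|\,\mathcal F_r\big)\le C\tau^{-\eta}d\,(t-r)^{-1/4}+e,$$
*where $e\ge0$ and $Ee\le C_A\tau^A$ for every $A$.*

**Proof.** Put $H=(t-r)^{1/4}$. Fix an integer $K$ with $2(1+\gamma)^{-K}\le\varepsilon/4$, and let $\eta'=(\eta/K)\wedge(\varepsilon/8)$. We may assume $d\le H/K$. Define
$$w_0=d,\quad w_{k+1}=w_k^{1/(1+\gamma)}\wedge(H/K),\qquad r_0=t,\quad r_{k+1}=r_k-w_{k+1}^4.$$
Then $w_k$ is nondecreasing, $w_{k+1}^{1+\gamma}\le w_k$, $w_K=H/K$ and $r_K\ge r$. For $k<K$ let
$$G_k=P_{r_k-r_{k+1}}X_{r_{k+1}}(x)+\sigma(X_{r_{k+1}}(x))\cdot\int_{r_{k+1}}^{r_k}\!\!\int p_{r_k-r'}(x-y)\,W(dr',dy).$$
Burkholder's inequality and (2.3)–(2.5) give $\|X_{r_k}(x)-G_k\|_j\le C_jw_{k+1}^{1+\gamma}$. Hence there is an event $\mathcal E$, holding w.o.p., on which for all $k<K$
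$$|X_{r_k}(x)-G_k|\le\tau^{-\eta'}w_k,\qquad|X_{r_k}(x)-X_{r_{k+1}}(x)|\le\tau^{-\eta'}w_{k+1}.$$
On $\mathcal E\cap\{|X_t(x)-a|\le d\}$, induction gives
$$|X_{r_k}(x)-a|\le(k+1)\tau^{-\eta'}w_k\le c_0/2\quad\text{for }k\le K.$$
By (1.4), all the events
$$B_k=\big\{|\sigma(X_{r_{k+1}}(x))|\ge c_0,\ |G_k-a|\le(K+1)\tau^{-\eta'}w_k\big\}\in\mathcal F_{r_k},\qquad k<K,$$
then occur.

Given $\mathcal F_{r_{k+1}}$, the variable $G_k$ is Gaussian with standard deviation $c|\sigma(X_{r_{k+1}}(x))|w_{k+1}$. So $P(B_k|\mathcal F_{r_{k+1}})\le C\tau^{-\eta'}w_k/w_{k+1}$. Successive conditioning gives
$$P\Big(\bigcap_kB_k\,\Big|\,\mathcal F_r\Big)\le C\tau^{-\eta}d/H.$$
Take $e=P(\mathcal E^c|\mathcal F_r)$. ∎

**Lemma 3.2.** *Let $d\ge\tau^2$ be dyadic. Let $f$ be a deterministic function, constant on $d$-cells, with $0\le f\le C$. Assume that its support lies in $\mathcal S$ and has diameter at most $1$. Then for $t\in[t_0,t_0+\tau]$,*
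$$Q:=\int_{t_0}^t\!\!\int p_{t-r}(x-y)^2f(X_r(y))\,dy\,dr\prec\tau^{1/4}\|f\|_{L^1}+\tau^4.$$

**Proof.** Sum Lemma 3.1 over the at most $\tau^{-2}$ cells in the support. For $t_0\le r'<r\le t$ this gives
$$E_{r'}f(X_r(y))\le C\tau^{-\eta}\|f\|_{L^1}(r-r')^{-1/4}+e,\qquad Ee\le C_A\tau^A.$$
Write $Q^j$ as $j!$ times an integral over $t_0=r_0<r_1<\dots<r_j<t$, and condition the last factor on $\mathcal F_{r_{j-1}}$. We have $\int p_{t-r}^2\,dy=C(t-r)^{-1/2}$ and
$$\int_{r'}^t(t-r)^{-1/2}(r-r')^{-1/4}dr\le C\tau^{1/4}.$$
Therefore
$$EQ^j\le Cj\,\tau^{1/4-\eta}\|f\|_{L^1}\,EQ^{j-1}+C_{A,j}\tau^A.$$
By induction, $\|Q\|_j\le C_{j,\eta}(\tau^{1/4-\eta}\|f\|_{L^1}+\tau^4)$ for all $j$ and $\eta$. ∎

## 4. Local Bounds on the Difference of Two Solutions

Put $u=X-Z$ and $w=\tau^{1/4}$. The growth of $\tilde\sigma$ is controlled by that of $\sigma$, so $Z$ has bounded moments. As $u_{t_0}=0$, we get
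$$u_r(y)\prec w\quad\text{for }r\in[t_0,t_0+\tau].\tag{4.1}$$

We measure the roughness of $\sigma$ near a level $a$ by
$$M(a)=\int\Big(1+\frac{|a-a'|}w\Big)^{-2}F(a')\,da',\qquad F=\sum_dd^{-sq}\omega_d^q,$$
where $d$ runs over the dyadic numbers in $[\tau^2,\tau^{1/8}]$. The function $F$ is supported in $\mathcal S$. By Lemma 2.1,
$$M(a)\le\|F\|_{L^1}\le C\log(1/\tau),\qquad M(a)\le\big(1+|a-a'|/w\big)^2M(a').\tag{4.2}$$
Define
$$\lambda=\frac{1-1/q}{1-s},\qquad\nu=\frac1{4(1-\gamma_0)},\qquad D(x)=w^\lambda M(X_{t_0}(x))+\tau^\nu.$$
Then $1<\nu<2$. By (2.2), $\lambda>3$ and $1-s\le1/q$. Consequently
$$w\le D(x)^{1-\gamma_0},\qquad w^{1-1/q}M(X_{t_0}(x))^{1/q}\le C\log(1/\tau)\,D(x)^{1-s}.\tag{4.3}$$

**Property $(P_\alpha)$.** $u_r(y)\prec\tau^{-\alpha}D(y)$, uniformly in $r\in[t_0,t_0+\tau]$ and $y\in\mathbb R$.

Since $D\ge\tau^2$, (4.1) gives $(P_2)$. Let $\theta=s\vee\gamma_0\in(3/4,1)$.

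**Lemma 4.1.** *For $0<\alpha\le2$, $(P_\alpha)$ implies $(P_{\theta\alpha})$.*

**Proof.** Fix $t\in[t_0,t_0+\tau]$, $x\in\mathbb R$ and $\eta\in(0,1/8)$. Put $\bar D=\tau^{-\alpha}D(x)$ and $M_x=M(X_{t_0}(x))$. Let $d$ be the smallest dyadic number with
$$d\ge(\tau^{-4\eta}\bar D)\wedge(\tau^{-\eta}w).$$
Then $\tau^2\le d\le2\tau^{-\eta}w\le\tau^{1/8}$. Let $J$ be the union of the $d$-cells that contain a point within $\tau^{-\eta}w$ of $X_{t_0}(x)$. Both $d$ and $J$ are $\mathcal F_{t_0}$-measurable. All points of $J$ are within $3\tau^{-\eta}w$ of $X_{t_0}(x)$, so Hölder's inequality gives
$$\int_J\omega_d^2\le|J|^{1-2/q}\Big(d^{sq}\int_JF\Big)^{2/q}\le C\tau^{-C\eta}w^{1-2/q}M_x^{2/q}d^{2s}.\tag{4.4}$$

Let $r\in[t_0,t]$ and $|y-x|\le\tau^{1/2-\eta}$. By (2.5), both $X_r(y)$ and $X_{t_0}(y)$ are w.o.p. within $\tau^{-\eta}w$ of $X_{t_0}(x)$. In that case $X_r(y)\in J$, and $D(y)\le4\tau^{-2\eta}D(x)$ by (4.2). With $(P_\alpha)$ and (4.1), this shows that w.o.p. $|u_r(y)|\le d$. By (1.2) and (2.1), w.o.p.
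$$|\sigma(X_r(y))-\tilde\sigma(Z_r(y))|\le Cd^{\gamma_0}+(\omega_d1_J)(X_r(y))+\tau^2.\tag{4.5}$$

Now $u_t(x)$ is the sum of a drift integral and the terminal value of a martingale $N$, where
$$\langle N\rangle_t=\int_{t_0}^t\!\!\int p_{t-r}(x-y)^2|\sigma(X_r(y))-\tilde\sigma(Z_r(y))|^2dy\,dr.$$
Consider, in this integral and in the drift integral, the points with $|y-x|>\tau^{1/2-\eta}$ and those at which the above bounds fail. By the Gaussian tail of $p$, the bounded moments of $X$ and $Z$, and Cauchy–Schwarz, their contribution has expectation $O(\tau^A)$ for every $A$. It is therefore $\prec\tau^4$.

We have $|X_{t_0}(x)|\le\tau^{-1}$ w.o.p., and on that event there are only polynomially many possible pairs $(d,J)$. Hence Lemma 3.2 applies to the random function $f=\omega_d^21_J$. By (4.5),
$$\langle N\rangle_t\prec w^2d^{2\gamma_0}+w\int_J\omega_d^2+\tau^4.$$
The drift integral is $\prec\tau d+\tau^4$. Using (4.4) and $d\le2\tau^{-4\eta}\bar D$, we obtain
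$$u_t(x)\prec\tau^{-C\eta}\big(w\bar D^{\gamma_0}+w^{1-1/q}M_x^{1/q}\bar D^s+\tau\bar D+\tau^2\big).$$
By (4.3) the first two terms in the bracket are $\prec\tau^{-\theta\alpha}D(x)$. So are the last two, because $\alpha(1-\theta)\le1$ and $D\ge\tau^2$. Since $\eta$ is arbitrary, the lemma follows. ∎

**Proof of Proposition 2.3.** By Lemma 4.1, $(P_{2\theta^k})$ holds for every $k$. Hence $u_t(x)\prec D(x)$. As $u$ has bounded moments, for each $\varepsilon\in(0,1)$ we have
$$E|u_t(x)|\le C\tau^{-\varepsilon}ED(x).$$
Lemma 3.1, with $r=t_0-\tau^\varepsilon$ and $\eta=\varepsilon/4$, gives
$$P(|X_{t_0}(x)-a|\le2^iw)\le C\tau^{-\varepsilon/2}2^iw\quad\text{for }a\in\mathcal S,\ i\ge0.$$
Summing over $i$ with weights $4^{-i}$, we get
$$EM(X_{t_0}(x))\le C\tau^{-\varepsilon/2}w\|F\|_{L^1}\le C\tau^{-\varepsilon}w.$$
Thus $E|u_t(x)|\le C\tau^{-2\varepsilon}(\tau^{(\lambda+1)/4}+\tau^\nu)$. Since $\lambda>3$ and $\nu>1$, it remains only to take $\varepsilon$ small. ∎

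This completes the proof of Theorem 1.1.

## 5. Proof of Theorem 1.2

In this section $b=0$. We first build a solution $U$ with weak sinks placed where $U$ is nearly zero. We then cancel the sinks, on average, by rare random sources. The net perturbation tends to zero, yet one source may grow to a macroscopic size.

Since $s<\frac23+\frac1{3q}$, we can choose $g\in(1/2,2/3)$ and $\chi\in(0,1-g)$ with $g+\chi/q>s$. Next choose $\kappa$ with
$$1+\frac1{2(1-g)}<\kappa<\frac52,\qquad\chi(\kappa-1)<\frac12.$$
Finally choose $\eta\in(0,1/4)$ so small that
$$\begin{gathered}(2g-1)(\kappa-1+2\eta)+2-\kappa<-2\eta,\\ \chi(\kappa-1+2\eta)<\tfrac12-2\eta,\qquad(1-\eta)(\tfrac52-\eta)>\kappa.\end{gathered}\tag{5.1}$$

**The coefficient.** The construction is a localized form of Assouad's embedding [A].

**Lemma 5.1.** *There is a $g$-Hölder $\sigma:\mathbb R\to\mathbb R^m$, constant outside a compact set, which satisfies (1.3) with $\sigma_1=\sigma$. It is the uniform limit of Lipschitz functions $\sigma_n$ such that $|\sigma_n|\equiv1$ and, with $c$ independent of $n$,*
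$$|\sigma_n(a+\xi)-\sigma_n(a)|\ge c\,\xi^g\quad\text{if }4^{-n}\le\xi\le1\text{ and }|a|\le\xi^\chi.\tag{5.2}$$

**Proof.** Let $\zeta$ be smooth and compactly supported, with $0\le\zeta\le1$ and $\zeta=1$ on $[-2,2]$. View $\mathbb R^{2N}$ as a sum of $N$ planes. For $k\ge0$ let
$$\phi_k(a)=2^{-gk}\zeta(2^{\chi k}a)(\cos2^ka,\sin2^ka),$$
with values in the plane numbered $k\bmod N$. Put $\phi=\frac18\sum_k\phi_k$, so that $|\phi|\le1/2$, and let $\sigma=(\sqrt{1-|\phi|^2},\phi)$. Define $\sigma_n$ in the same way using only $k\le2n$.

For $1\le j\le\infty$, both $\phi_k$ and $2^{-k}\phi_k'$ have $L^j$ norm at most $C2^{-k(g+\chi/j)}$. This gives the Hölder continuity and (1.3).

Let $2^{-k-1}<\xi\le2^{-k}$ and $|a|\le\xi^\chi$. Then $|\phi_k(a+\xi)-\phi_k(a)|\ge2\sin(1/4)\,2^{-gk}$. The other terms in the same plane have total increment at most $C(2^{-gN}+2^{-(1-g)N})2^{-gk}$. So (5.2) holds if $N$ is large. ∎

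Since $|\sigma_n|\equiv1$, the noise $\sigma_n(Y)\cdot W$ is white for every predictable $Y$. Thus every stochastic convolution against such a noise has the same Gaussian law.

Put
$$L_k=2^{-k},\qquad\ell_k=L_k^\kappa,\qquad R_k=L_k^{1-\eta},\qquad\delta_k=L_k^\eta.$$
Fix a large $n$, and write $L=L_n$ and $\epsilon_n=L^{5/2-\kappa}$. All constants below are independent of $n$.

**A solution with sinks.** Let $\mathcal Z$ be the grid of points $z=(t,x)=(iL^2,jL)$ in $(0,1]\times[0,1)$. Let $\psi_z=3\ell_np_{L^2}(\cdot-x)$. An *impulse* $f$ at time $t$ adds $f$ to the current profile.

Let $\Gamma\ge1$ and $\vartheta\in(0,1)$ be parameters. Let $U$ start from $0$ and solve (1.1) with coefficient $\sigma_n$, except that it receives the impulse $-\vartheta\epsilon_nA_z\psi_z$ at time $t$ for each $z\in\mathcal Z$. The indicators $A_z$ are defined recursively in time by
$$\bar A_z=1\{|U_{t-}(x)|\le L^{1/2}\},\qquad A_z=\bar A_z1\{t<S\}.$$
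To define $S$, let $\bar\mu$ and $\mu$ be the measures giving masses $L^{5/2}\bar A_z$ and $L^{5/2}A_z$ to $z$. Then $U=G-K$, where
$$G_r(y)=\int_0^r\!\!\int p_{r-r'}(y-y')\,\sigma_n(U_{r'}(y'))\cdot W(dr',dy'),$$
$$K_r(y)=3\vartheta\int_{t\le r}p_{r-t+L^2}(y-x)\,\mu(dt,dx).$$
Let $S$ be the first grid time $t\le1$ at which one of the following occurs, with $S=\infty$ if there is none.

(i) For some $0\le k\le n$, some dyadic $L_k^2\times L_k$ box has received $\bar\mu$-mass greater than $\Gamma L_k^{5/2-\eta}$ by time $t$.

(ii) $|G_t(y)-G_t(x)|>\Gamma(|y-x|^{1/2-\eta}+|y-x|)$ for some $x\in[0,1]$ and $y\in\mathbb R$.

All these objects are adapted to $W$. By (i), the total mass $|\mu|$ is at most $\Gamma$, and
$$\mu(Q)\le C\Gamma l^{5/2-\eta}\quad\text{for every }l^2\times l\text{ box }Q\text{ with }l\ge L.\tag{5.3}$$
Write $h=r-t+L^2$. Splitting into dyadic ranges of $h$ gives, for $i=0,1$,
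$$\int_{r'\le t\le r}h^{-i/2}p_{2h}(y-x)\,\mu(dt,dx)\le C\Gamma(r-r'+L^2)^{(3/2-i-\eta)/2}.\tag{5.4}$$
Let $K_{r',r}$ be the part of $K_r$ coming from grid times in $[r',r]$. For $r\le2$, (5.4) yields
$$0\le K_{r',r}\le C\vartheta\Gamma(r-r'+L^2)^{5/8},\qquad|\partial_yK_r|+|\partial_yK_{r-}|\le C\vartheta\Gamma.\tag{5.5}$$

**Lemma 5.2.** *There are $\Gamma$ and $c_1,\vartheta_0>0$ such that $E|\mu|\ge c_1$ for all $n$ and all $\vartheta\le\vartheta_0$.*

**Proof.** Fix $z=(t,x)$. Let $f=1_{[-L^{1/2},L^{1/2}]}$, and let $V(h)=\sqrt{h/\pi}$, the variance of the stochastic convolution at time $h$. For grid times $r<t$, including $r=0$, put
$$\Phi_r=(P_{V(t-r)}f)\big(P_{t-r}U_r(x)\big).$$
Then $E_{t-L^2}\bar A_z=\Phi_{t-L^2}$. In the absence of sinks $\Phi$ would be a martingale. Since $\sup|(P_{V(h)}f)'|\le CL^{1/2}h^{-1/2}$, (5.5) gives, for grid times $r'<r<t$,
$$|E_{r'}\Phi_r-\Phi_{r'}|\le C\vartheta\Gamma L^{1/2}(t-r)^{-1/2}(r-r')^{5/8}.$$
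Sum this along the times $t-2^iL^2$ to get
$$|E_r\bar A_z-\Phi_r|\le C\vartheta\Gamma L^{1/2}.$$
If $\vartheta\Gamma$ is smaller than a constant, it follows that
$$E\bar A_z\ge cL^{1/2},\qquad E_r\bar A_z\le CL^{1/2}(t-r)^{-1/4},$$
with $c,C$ independent of $\Gamma$. The first bound gives $E|\bar\mu|\ge c$.

Let $Q$ be a dyadic $l^2\times l$ box with $L\le l\le1$. By the second bound, the mass that $Q$ receives after any grid time has conditional mean at most $Cl^{5/2}$. A single grid time contributes at most $lL^{3/2}\le l^{5/2}$. Expanding moments as in Lemma 3.2 gives $\|\bar\mu(Q)\|_j\le C_jl^{5/2}$ for all $j$.

A union bound over boxes now shows that the probability of (i) tends to $0$ as $\Gamma\to\infty$, uniformly in $n$ and in $\vartheta\le c/\Gamma$. The same holds for (ii), by the Hölder continuity of the Gaussian field $G$. Finally,
$$E|\mu|\ge E|\bar\mu|-\|\,|\bar\mu|\,\|_2\,P(S<\infty)^{1/2}.$$
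Take $\Gamma$ large, and then $\vartheta_0$ small. ∎

We fix this $\Gamma$ and assume $\vartheta\le\vartheta_0$. Constants may now depend on $\Gamma$, but not on $\vartheta$.

**Clusters.** Let $k_0$ be a large integer, and put $\ell_*=\ell_{k_0}$. For each $z=(t,x)$ with $A_z=1$ we construct a process $v\ge0$ in stages $k=n,n-1,\dots,k_0+1$.

Stage $k$ starts at a stopping time $T_k$, from a profile of mass $\ell_k$ supported in $\{|y-x|\le R_{k+1}\}$. Initially $T_n=t$ and
$$v_t(y)=\ell_nL^{-1}(1-|y-x|/L)^+\le\psi_z(y).$$
During the stage, $U+v$ solves (1.1) with coefficient $\sigma_n$ and receives the same impulses as $U$. Thus
$$\partial_rv=\tfrac12\Delta v+D\cdot\dot W,\qquad D=\sigma_n(U+v)-\sigma_n(U),$$
and $v\ge0$ by Lemma 2.2.

Let $I_k=\{|y-x|\le2^{-\eta/2}R_k\}$ and $O_k=\{|y-x|\le R_k\}\setminus I_k$. Choose a smooth $\zeta_k$ with $1_{I_k}\le\zeta_k\le1_{I_k\cup O_k}$ and $|\zeta_k''|\le CR_k^{-2}$. Put
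$$N_r=\ell_k+\int_{T_k}^r\!\!\int\zeta_kD\cdot dW.$$
The stage ends at the first time $r$ at which one of the following holds.

(a) $N_r=(1+\delta_k)\ell_{k-1}$.

(b) $N_r=2\delta_k\ell_k$.

(c) $r=T_k+L_k^2$.

(d) $\int_{T_k}^r\int_{O_k}v\,dy\,dr'=\delta_k^2\ell_kL_k^2$.

(e) One of the stochastic convolutions of $\sigma_n(U)\cdot W$ and $\sigma_n(U+v)\cdot W$ over $[T_k,r]$ has absolute value at least $L_k^{1/2-\eta}(1+|y|)$ at some $y$.

We have $\langle v_r,\zeta_k\rangle=N_r+\frac12\int_{T_k}^r\langle v_{r'},\zeta_k''\rangle dr'$. So (d) ensures that, throughout the stage,
$$|\langle v_r,\zeta_k\rangle-N_r|\le\tfrac12\delta_k\ell_k.\tag{5.6}$$

The stage is *passed* if (a) holds at its end. We then call the end time $T_{k-1}$ and say that $z$ *reaches level $k-1$*. By (5.6) we may replace $v$ by a multiple of $\zeta_kv$ which has mass $\ell_{k-1}$ and is at most $v$. If the stage is not passed, the construction stops.

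By convention, $z$ reaches level $n$ if $A_z=1$. Call $z$ *good* if it reaches level $k_0$. This event depends only on $W$.

**Lemma 5.3.** *If $k_0$ is large, then on the event that $z$ reaches level $k>k_0$,*
$$2^{-\kappa}(1-C\delta_k)\le P(\text{stage }k\text{ is passed}\mid\mathcal F_{T_k})\le2^{-\kappa}.$$

**Proof.** All probabilities and expectations are conditional on $\mathcal F_{T_k}$. The upper bound follows from optional stopping for the positive martingale $N$. For the lower bound we show that each of (c), (d) and (e) ends the stage with probability at most $C\delta_k$.

The mean of $v$ follows the heat flow, and $O_k$ is at distance at least $cR_k$ from the initial support. Markov's inequality bounds the probability of (d) by $C\delta_k^{-2}\exp(-cL_k^{-2\eta})\le C\delta_k$.

In (e), divide either convolution by $1+|y|$ and take the supremum over $y$ and over times up to $T_k+L_k^2$. By Kolmogorov's criterion the result has $L^j$ norm at most $C_jL_k^{1/2-\eta/2}$. Markov's inequality gives the required bound.

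To treat (c), note that $r-t\le2L_k^2$ during the stage. Write
$$U_r(y)=U_{t-}(x)+\big(P_{r-t}G_t(y)-G_t(x)\big)+\big(G_r-P_{r-t}G_t\big)(y)-\big(K_r(y)-K_{t-}(x)\big).$$
We bound the four terms using, in order, $\bar A_z=1$, condition (ii) and $t<S$, condition (e) for stages $n,\dots,k$, and (5.5). For $y\in I_k$ this gives
$$|U_r(y)|\le L^{1/2}+CR_k^{1/2-\eta}+C\sum_{j\ge k}L_j^{1/2-\eta}+CR_k\le CL_k^{1/2-2\eta}.$$
The replacements between stages only lower $v$. Hence (e) also gives, for $y\in I_k$,
$$v_r(y)\le L^{\kappa-1}+C\sum_{j\ge k}L_j^{1/2-\eta}\le1.$$
Put $d_k=\delta_k\ell_k/(4R_k)=\frac14L_k^{\kappa-1+2\eta}$. By (5.1), $d_k\ge4^{-n}$ and $|U_r|\le d_k^\chi$ on $I_k$. So (5.2) shows that
$$|D|^2\ge c\,d_k^{2g-1}v\quad\text{on }I_k\cap\{v\ge d_k\}.$$

Suppose the stage lasts for the full time $L_k^2$. By (b), (d) and (5.6), the space-time integral of $v$ over $I_k$ is at least $\delta_k\ell_kL_k^2$. The set $\{v<d_k\}$ contributes at most $2R_kd_kL_k^2$, which is half of this. By the first inequality in (5.1), at the end of the stage
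$$\langle N\rangle\ge c\,d_k^{2g-1}\delta_k\ell_kL_k^2\ge\ell_k^2/\delta_k.$$
On the other hand $0\le N\le C\ell_k$, so $E\langle N\rangle\le C\ell_k^2$. Thus (c) has probability at most $C\delta_k$.

Optional stopping now gives
$$\ell_k\le(1+\delta_k)\ell_{k-1}\big(P(\text{passed})+C\delta_k\big)+2\delta_k\ell_k.$$
Since $\ell_k/\ell_{k-1}=2^{-\kappa}$, this is the lower bound. ∎

Fix $k_0$ so large that the lemma applies and $\prod_{k>k_0}(1-C\delta_k)\ge1/2$. Let
$$\Lambda=\epsilon_n\,\#\{z\in\mathcal Z:z\text{ is good}\}.$$

**Lemma 5.4.** *There is $c_2>0$, independent of $n$ and $\vartheta$, such that $P(\Lambda\ge c_2)\ge c_2$ for all large $n$.*

**Proof.** We have $\epsilon_n\ell_n=L^{5/2}$. Lemmas 5.2 and 5.3 give $E\Lambda\ge c_1/(2\ell_*)$. By the Paley–Zygmund inequality it suffices to show that $E\Lambda^2\le C$.

For $k_0\le k\le n$, let $\mathcal N^{z,k}$ be $\ell_n$ plus the accumulated increments of $N$ over those of the stages $n,\dots,k+1$ that are performed. This is a bounded martingale. It is positive, because each replacement lowers $N$. If $z$ reaches level $k$, then $\mathcal N^{z,k}_\infty\ge\ell_k$. Its stochastic integrand vanishes outside
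$$[t,t+2L_{k+1}^2]\times[x-R_{k+1},x+R_{k+1}].$$

Take $z=(t,x)$ and $z'=(t',x')$ with $t\le t'$. Let $k=k(z,z')$ be the smallest integer in $[k_0,n]$ with
$$4R_{k+1}\le\sqrt{t'-t}+|x-x'|,$$
and put $k=n$ if there is none. Then $\mathcal N^{z,k}$ and $\mathcal N^{z',k}$ are orthogonal: either their rectangles have disjoint interiors, or $k=n$ and both are constant.

Apply the upper bound of Lemma 5.3 to whichever point reaches level $k$ later. Then use orthogonality and condition on $\mathcal F_{t'}$. This gives
$$\begin{aligned}P(z,z'\text{ good})&\le\frac{2\ell_k}{\ell_*}P(z,z'\text{ reach level }k)\\&\le\frac2{\ell_*\ell_k}E\big[A_zA_{z'}\mathcal N^{z,k}_\infty\mathcal N^{z',k}_\infty\big]=\frac{2\ell_n}{\ell_*\ell_k}E\big[A_zA_{z'}\mathcal N^{z,k}_\infty\big].\end{aligned}$$

For fixed $z$ and $k$, the points $z'$ with $k(z,z')=k$ lie in a parabolic box of size $CR_k$. By (5.3), the sum of $A_{z'}$ over these points is at most $CL^{-5/2}R_k^{5/2-\eta}$. Also $E[A_z\mathcal N^{z,k}_\infty]=\ell_nEA_z$. Hence
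$$E\Lambda^2\le C\,E|\mu|\sum_{k\ge k_0}\frac{R_k^{5/2-\eta}}{\ell_k}\le C\sum_kL_k^{(1-\eta)(5/2-\eta)-\kappa}.$$
The last series converges by (5.1). ∎

**Proof of Theorem 1.2.** Let $(B_z)$ be independent Bernoulli variables with mean $\vartheta\epsilon_n$, independent of $W$, and include them in $\mathcal F_0$. Let $X^n$ and $Y^n$ start from $0$ and solve (1.1) with coefficient $\sigma_n$. The process $X^n$ receives no impulses, and $Y^n$ receives the impulses $A_z(B_z-\vartheta\epsilon_n)\psi_z$. Fix $\varphi\in C_c^\infty$ with $1_{[-1,2]}\le\varphi\le1$.

By Lemma 2.2, applied between successive impulses and replacements, $X^n\ge U$ and $Y^n\ge U$. Moreover, if $A_z=B_z=1$, then $Y^n\ge U+v$ throughout the construction of the cluster of $z$. Therefore
$$\sup_{r\le2}\langle Y^n_r-U_r,\varphi\rangle\ge\ell_*\quad\text{if }B_z=1\text{ for some good }z.\tag{5.7}$$

The process $\langle X^n_r-U_r,P_{3-r}\varphi\rangle$, $r\le2$, is a nonnegative submartingale with mean at most $3\vartheta\Gamma$. Also $P_{3-r}\varphi\ge c\varphi$ for these $r$. By Doob's inequality we can fix $\vartheta$ so small that
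$$P\Big(\sup_{r\le2}\langle X^n_r-U_r,\varphi\rangle\ge\ell_*/2\Big)\le c_2/2.$$
By Lemma 5.4, the event
$$H_n=\Big\{\Lambda\ge c_2,\ \sup_{r\le2}\langle X^n_r-U_r,\varphi\rangle<\ell_*/2\Big\}$$
then has probability at least $c_2/2$. It depends only on $W$. Given $W$, the probability that $B_z=1$ for some good $z$ is at least $1-e^{-\vartheta\Lambda}$. So (5.7) implies that, for all large $n$,
$$P\Big(\sup_{r\le2}\langle Y^n_r-X^n_r,\varphi\rangle\ge\ell_*/2\Big)\ge c_3:=\frac{c_2}2\big(1-e^{-\vartheta c_2}\big)>0.\tag{5.8}$$

It remains to show that the impulses disappear in the limit. Write $Y^n=\tilde Y^n+J^n$, where $\tilde Y^n$ is the stochastic convolution of $\sigma_n(Y^n)\cdot W$ and
$$J^n_r=\sum_{z:\,t\le r}A_z(B_z-\vartheta\epsilon_n)P_{r-t}\psi_z.$$
Given $W$, the summands are independent and centered. By (5.4) with $i=1$, on any bounded time interval
$$EJ^n_r(y)^2\le9\vartheta\ell_n\,E\int_{t\le r}p_{r-t+L^2}(y-x)^2\mu(dt,dx)\le C\ell_n\to0.$$
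The process $\langle J^n_r,\varphi\rangle-\frac12\int_0^r\langle J^n_{r'},\varphi''\rangle dr'$ is, given $W$, a martingale with variance at most $C\ell_n$. Hence $\sup_{r\le2}|\langle J^n_r,\varphi\rangle|\to0$ in probability.

Both $X^n$ and $\tilde Y^n$ have the fixed Gaussian law of the stochastic convolution. So $(X^n,\tilde Y^n,W)$ is tight, and along a subsequence it converges in law to some $(X,X',W)$. Recall that $\sigma_n\to\sigma$ uniformly, $\sigma$ is uniformly continuous, and $J^n\to0$. The usual passage to the limit in the martingale problem shows that $X$ and $X'$ both solve (1.1) from $0$. They do so with the same noise $W$, which is white in their joint filtration. By (5.8) and the portmanteau theorem,
$$P\Big(\sup_{r\le2}\langle X'_r-X_r,\varphi\rangle\ge\ell_*/4\Big)\ge c_3>0.$$
Thus pathwise uniqueness fails. ∎
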